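\documentclass[10pt, leqno]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\titleformat{\section}[block]{\scshape\filcenter}{\thesection.}{3pt}{}
\titleformat{\subsection}[block]{\scshape\filcenter}{\thesubsection.}{3pt}{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}

\title{\large\textbf{UNIQUENESS OF ASYMPTOTICALLY CYLINDRICAL $\kappa$-SOLUTIONS TO THE RICCI FLOW IN ALL DIMENSIONS}}
\author{Claude}
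\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider ancient $\kappa$-solutions whose blow-down is a cylinder $\R^k\times S^m$, for arbitrary $k\geq1$ and $m\geq2$. We show that such a solution is determined, up to isometry and translation in time, by the quadratic invariant of Bamler and Lai and by the limit of its maximal scalar curvature as $t\to-\infty$. No symmetry is assumed. The compact solutions are exactly the known $(k-1)$-parameter family of ancient ovals, up to scaling. The noncompact solutions which do not split off a line are steady solitons, and there is at most one for each value of the invariants.
\end{abstract}

\section{Introduction}

Perelman \cite{Per02} introduced ancient $\kappa$-solutions as models for the regions of high curvature in a Ricci flow. They are the complete, nonflat ancient solutions which have bounded nonnegative curvature operator and are $\kappa$-noncollapsed on all scales. In dimension three, the simply connected ones are the sphere, the cylinder, the Bryant soliton, and Perelman's oval, by work of Brendle \cite{Bre20} and Brendle, Daskalopoulos, and Sesum \cite{BDS21}. The work of Brendle and Naff \cite{BN23}, together with \cite{LZ22} and \cite{BDNS23}, gives the same list in higher dimensions for solutions which are uniformly PIC. That assumption allows only one Euclidean direction in the blow-down. Conversely, Hebbar \cite{Heb26} showed that it holds whenever the blow-down is $\R\times S^{n-1}$.

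With two or more Euclidean directions, the solutions come in continuous families. Steady solitons were constructed by Lai \cite{Lai24} and by Chan, Lai, and Lee \cite{CLL25}. Compact solutions, called ovals, were constructed by Haslhofer \cite{Has24}, who conjectured a classification in dimension four, and by Bamler and Lai \cite{BL26}. We study the following class.

\begin{definition}
Let $k\geq1$, $m\geq2$, and $n=k+m$. An ancient $\kappa$-solution $(M^n,g(t))$, $t\leq0$, is cylindrical of type $(k,m)$ if there is a base point $o\in M$ such that $(M,|t|^{-1}g(t),o)$ converges to $\R^k\times S^m(\sqrt{2(m-1)})$ as $t\to-\infty$. We put $R_\infty:=\lim_{t\to-\infty}\sup_MR(\cdot,t)$.
\end{definition}

By \cite{BL26} and \cite{CMZ21}, it is equivalent to ask that one of Perelman's asymptotic shrinkers be this cylinder. Bamler and Lai attach to each such solution an invariant $\Q=(q_1,\dots,q_k)$, $0\leq q_1\leq\dots\leq q_k$, which scales like a length and is unchanged by translations in time.

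\begin{theorem}[{\cite[Section 1.2]{BL26}}]\label{BL}
If two solutions of type $(k,m)$ have the same $\Q$, then in suitable cylindrical charts around the base points the metrics $|t|^{-1}g(t)$ agree on compact sets, with all derivatives, to every order in $1/\log|t|$. Each value of $\Q$ is attained by a solution $\mathcal M_\Q$ which is the product of $\R^l$ with a compact, $\mathbb Z_2^{k-l}\times SO(m+1)$-invariant solution. Here $l$ is the number of vanishing entries of $\Q$.
\end{theorem}

Bamler and Lai classify the solutions with $\Q=0$ and leave the general classification open. Our main result is the required uniqueness theorem. We denote by $\lambda_1\leq\dots\leq\lambda_n$ the eigenvalues of the Ricci tensor.

\begin{theorem}\label{main}
Let $(M,g(t),o)$ and $(\tilde M,\tilde g(t),\tilde o)$ be cylindrical $\kappa$-solutions of type $(k,m)$. Assume that $R_\infty=\tilde R_\infty$ and
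\begin{equation}\label{hyp}
\lim_{t\to-\infty}|t|(\log|t|)^2\big(\lambda_i(o,t)-\tilde\lambda_i(\tilde o,t)\big)=0\qquad\text{for }1\leq i\leq k.
\end{equation}
Then the two solutions are isometric after a translation in time.
\end{theorem}

\begin{corollary}\label{class}
A cylindrical $\kappa$-solution of type $(k,m)$ is determined by $(\Q,R_\infty)$, up to isometry and translation in time. If $R_\infty=0$, it is $\mathcal M_\Q$. In particular, the compact solutions correspond bijectively to the vectors $0<q_1\leq\dots\leq q_k$. If $R_\infty>0$, then $q_1=0$, and the solution is the product of a Euclidean space with a steady gradient soliton of positive sectional curvature.
\end{corollary}

For $k\geq2$ and $\Q\neq0$, uniqueness was known for four-dimensional steady solitons, by work of Fang \cite{Fan26a,Fan26b} and Deng \cite{Den26}. For ovals, asymptotics under a symmetry assumption are derived in \cite{DDSZ26}. Fang and Deng also show that every value of their invariant occurs. We do not prove the corresponding existence statement for solitons in higher dimensions. The proof of Theorem \ref{main} does not use \cite{BL26}.

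Let us describe the argument. In Section 2, we prove that the parabolic Lichnerowicz equation on a $\kappa$-solution obeys the estimates of the scalar heat equation, up to a power of the curvature. In Section 3, we combine this with the Lie bracket argument of \cite{Bre20,BN23} to obtain an action of $SO(m+1)$. In Sections 4 and 5, we construct $k$ ancient solutions of the heat equation. Together with the orbits of the action, they embed spacetime into $\R^{n+1}$, including the regions where the orbits close up. Only the core of a soliton and the late times of an oval are left out. Two solutions can therefore be subtracted, and no cap has to be glued in. In Section 6, we show that a weighted norm of the difference attains its maximum near the base point. This blow-up argument is modeled on the semi-local maximum principle of Bamler and Kleiner \cite{BK22}. The problem then reduces to a linear system of ordinary differential equations, which we treat in Section 7. This settles the compact case. In Section 8, we carry the comparison across the core of a soliton, using an idea of Fang \cite{Fan26b}.

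The corresponding results for mean curvature flow are due to Angenent, Daskalopoulos, and Sesum \cite{ADS20} for two-convex ovals, and to Bamler and Lai \cite{BL25} in general; see also \cite{CDZ26}. Proposition \ref{key} plays the role of the leading mode condition in \cite{BL25}.

\section{Preliminaries}

Throughout, $(M,g(t),o)$ is cylindrical of type $(k,m)$. We write $\Box=\partial_t-\Delta$ and $\tau=-\log|t|$. The positive constants $C$ and $c$ may depend on the solution. Solutions of linear parabolic equations are understood to have at most exponential growth in space.

\subsection{Basic Estimates}

We use the following facts from Sections 7 and 11 of \cite{Per02}; see also \cite[Chapters 19 and 20]{CCG10}. We have $\partial_tR\geq0$ and $|\nabla^l\Rm|\leq C_lR^{1+l/2}$. Any sequence of rescalings with $R=1$ at the base points subconverges to a complete, $\kappa$-noncollapsed ancient solution with nonnegative curvature operator. Let $\ell$ be the reduced distance from $(x_0,0)$, let $p_t$ be points with $\ell(p_t,t)\leq C$, and put $\rho(x,t)=|t|^{-1/2}d_t(p_t,x)$. Then
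\begin{equation}\label{ell}
|t|R\leq C(1+\rho)^2,\qquad\rho^2\leq C(1+\ell),\qquad\Box(|t|\ell)\geq-\tfrac n2 .
\end{equation}
Except in Lemma \ref{ricci}, we take $x_0=p_t=o$. This is allowed because $R(o,t)\leq C/|t|$. The gradient estimate then gives $|t|R\geq c(1+\rho)^{-2}$ for $t\leq-1$.

Let $\nu_{x,t;s}$ be the conjugate heat kernel measure at time $s$ based at $(x,t)$, and let $\nu_t=\nu_{o,0;t}$. The heat equation preserves Lipschitz bounds. By Hein and Naber \cite{HN14}, a $1$-Lipschitz function $F$ with mean zero satisfies
\begin{equation}\label{conc}
\int e^{\lambda F}d\nu_{x,t;s}\leq e^{\lambda^2(t-s)}.
\end{equation}
By \eqref{ell}, $\int\rho\,d\nu_{p_t,t;s}\leq C$ and $\int\rho\,d\nu_s\leq C$. Hence, for $\lambda>0$,
\begin{equation}\label{moment}
\int\rho\,d\nu_{x,t;s}\leq C+\sqrt{t/s}\,\rho(x,t),\qquad\int e^{\lambda\rho}d\nu_{x,t;s}\leq C(\lambda)\,e^{\lambda\sqrt{t/s}\,\rho(x,t)},
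\end{equation}
and $\int e^{\lambda\rho}d\nu_s\leq C(\lambda)$. For a tensor $h$, we define $\|h\|_t=\sup_Me^{-\rho}|h|$ at time $t$.

\begin{lemma}\label{split}
We have $M=\R^l\times N$, where either $l=k$, or $N$ is cylindrical of type $(k-l,m)$ and has positive sectional curvature.
\end{lemma}
\begin{proof}
Apply \cite[Lemma 8.3]{Per02} to two lifts of $o$. This shows that every loop at $o$ is homotopic to one of length at most $C\sqrt{|t|}$, so $M$ is simply connected. Exactly one de Rham factor $N$ has a nonflat blow-down. The others have reduced volume one and are flat. If $l<k$, then $N$ is not Einstein, so its holonomy is the full orthogonal or unitary algebra. By Hamilton's strong maximum principle \cite{Ham86}, the curvature operator is positive on this algebra. In both cases the sectional curvature is positive.
\end{proof}

\subsection{The Parabolic Lichnerowicz Equation}

The equation $\partial_th=\Delta_Lh$ is satisfied by $\Ric$, and by $\nabla^2u$ if $\Box u=0$. If a vector field satisfies $\partial_tU-\Delta U-\Ric(U)=S$, then
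\begin{equation}\label{vector}
(\partial_t-\Delta_L)\Lie_Ug=\Lie_Sg,\qquad\Box|U|\leq|S|;
\end{equation}
see \cite[Section 2]{BN23}. The next result takes the place of the estimates in \cite{AC05} and \cite[Appendix B]{BN23}. Our use of the operator $\Box-R$ is borrowed from \cite{BCW19}.

\begin{proposition}\label{linear}
There is $q>1$ such that, if $\partial_th=\Delta_Lh$ on $[s,t]$ and $s\leq-1$, then
\begin{align}
|h|(x,t)&\leq C\,(1+|s|R(x,t))\,\sup|h(\cdot,s)|,\label{sharp}\\
|h|(x,t)&\leq C\,(1+|s|R(x,t))^n\Big(\int(e^\rho|h|)^q\,d\nu_{x,t;s}\Big)^{1/q}.\label{local}
\end{align}
If $s\leq100t<0$, then for every $l\geq0$ we have at time $t$
\begin{equation}\label{gain}
|t|^{l/2}|\nabla^lh|\leq C_l\,(s/t)^n\,e^{\rho/4}\,\|h\|_s .
\end{equation}
\end{proposition}
\begin{proof}
Since the sectional curvature is nonnegative, the equation preserves the condition $h\geq0$. Comparison with the solution $g+2(t-s)\Ric$ gives \eqref{sharp}. The estimate \eqref{gain} follows from \eqref{local}, \eqref{ell}, \eqref{moment}, and interior estimates at the curvature scale. We now prove \eqref{local}.

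\textit{Step 1:} There is $\delta_0>0$ such that, at each point, either $2\lambda_n\leq(1-\delta_0)R$, or else $|\nabla R|^2\leq\frac1{20}R^3$ and $2|\Ric|^2\geq\frac{19}{20}R^2$. Indeed, consider a limit with $2\lambda_n=R$ at the base point, and let $e$ be a corresponding eigenvector. All planes orthogonal to $e$ have zero curvature, so the image of $\Rm$ lies in $e\wedge e^\perp$. By \cite{Ham86}, this image is a Lie algebra. It is therefore one-dimensional, and the limit is locally the product of $\R^{n-2}$ with a surface. The surface is round by \cite[11.3]{Per02}, and the claim follows.

\textit{Step 2:} In an eigenbasis of $h$, the curvature term is $\sum K_{ij}h_ih_j\leq\lambda_n|h|^2$. Thus $\Box|h|\leq2\lambda_n|h|$. Let $u=|h|^{1+\eps}(|s|R)^{-2\eps}$ with $0<\eps<1$. Completing the square in $\nabla\log|h|$, we obtain
\[
\frac{\Box u}{u}\leq2(1+\eps)\lambda_n-4\eps\frac{|\Ric|^2}{R}+8\eps\frac{|\nabla R|^2}{R^2}.
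\]
If $\eps$ is small, Step 1 gives $\Box u\leq(1-\delta)Ru$ with $\delta=\eps/2$.

\textit{Step 3:} Solve $\Box u_0=0$ and $\Box u_1=Ru_1$, with $u_1=e^{-\rho/2}$ and $u_0^\delta u_1^{1-\delta}=u$ at time $s$. By concavity, $u_0^\delta u_1^{1-\delta}$ is a supersolution of $\Box-(1-\delta)R$, so it dominates $u$. At time $s$, we have $u_0\leq C(e^\rho|h|)^q$ with $q=(1+\eps)/\delta$. The integral of $u_1$ is constant in time, and it is at most $C|s|^{n/2}$ by volume comparison. By noncollapsing and the mean value inequality at the scale $(R+|s|^{-1})^{-1/2}$, we get $u_1\leq C(1+|s|R)^{n/2}$. This proves \eqref{local}.
\end{proof}

\section{Rotational Symmetry}

For each $t\ll0$, we fix a chart centered at $o$ in which the rescaled flow is close to the shrinking cylinder $\bar g$ on a large region. We denote by $z$ the Euclidean coordinate on the cylinder and put $y=z/\sqrt{|t|}$.

\begin{proposition}\label{symmetry}
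The flow is invariant under an action of $SO(m+1)$ which converges, in these charts, to the standard action on $\R^k\times S^m$.
\end{proposition}
\begin{proof}
\textit{Step 1:} Let $h$ solve the Lichnerowicz equation on the cylinder, with $|h|\leq Ce^{C|z|}$ at time $-\frac12$. We decompose $h$ into modes on $S^m$ as in \cite[Section 3]{BN23}. In an orthonormal frame, each coefficient is a power $|t|^\gamma$ times a solution of the heat equation on $\R^k$. A mode which is not $SO(m+1)$-invariant has $\gamma\geq\gamma_0:=\frac1{2(m-1)}$, with one exception. The exception is $\psi\,g_{S^m}$ with $\psi$ a first spherical harmonic, for which $\gamma=\gamma_0-\frac12$. In this case we subtract from the heat solution its value at $(0,0)$, and gain a factor $|t|^{1/2}$. The term subtracted is the Lie derivative of $\bar g$ along a conformal field $\Theta$ of $S^m$. Hence, for large $\Lambda$, after rescaling the time $-1/\Lambda$ to $-1$, we have
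\[
h=h^{\rm inv}+\Lie_\Theta\bar g+h^{\rm dec},\qquad|h^{\rm dec}|+|\nabla h^{\rm dec}|\leq C\Lambda^{-\gamma_0}e^{|y|/4}.
\]
Here $h^{\rm inv}$ is invariant, and $h^{\rm inv}$, $\Theta$, and their derivatives are bounded by $C(\Lambda)e^{|y|/4}$.

\textit{Step 2:} Let $\mathfrak k=\mathfrak{so}(m+1)\oplus\mathfrak e(k)$ be the Killing algebra of the cylinder. Fix a basis $K_a$ of $\mathfrak{so}(m+1)$ with $|K_a|\leq1$ at time $-1$, and write $K_a=\sum c_{abc}[K_b,K_c]$. Let $\eta>0$. We call a family $U_a$ of compactly supported vector fields admissible at time $t$ if, after rescaling $t$ to $-1$, we have $\|U_a\|\leq2$, and the $L^2(\{|y|\leq1\})$-projection of $U_a$ to $\mathfrak k$ is within $\eta$ of $K_a$. Let $e(t)$ be the infimum of $\max_a\|\Lie_{U_a}g\|_t$ over admissible families. Cutting off $K_a$ shows that $e(t)\to0$ as $t\to-\infty$.

We claim that $e(t)\leq\frac12e(\Lambda t)$ for $t\ll0$, if $\Lambda$ is large and $\eta\leq\eta_0(\Lambda)$. Otherwise, there are times $t_j\to-\infty$ and families, admissible at time $\Lambda t_j$, with $\|\Lie_{U_a}g\|<\eps_j:=2e(t_j)$. By Korn's inequality, they subconverge to Killing fields $K_a'$ within $\eta$ of $K_a$. Evolve them by $\partial_tU=\Delta U+\Ric(U)$. At time $t_j$, they converge smoothly to $K_a'$. By \eqref{moment}, \eqref{vector}, and \eqref{gain}, the tensors $U_a$ and $\eps_j^{-1}\Lie_{U_a}g$ and their derivatives are bounded there by $C(\Lambda)e^{\rho/4}$. By \eqref{local}, $\eps_j^{-1}\Lie_{U_a}g$ subconverges to a solution $h_a$ as in Step 1.

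At time $t_j$, put $V_a=U_a-\eps_j\Theta_a$, where $\Theta_a$ is cut off at a radius tending slowly to infinity. Put $X_a=\sum c_{abc}[V_b,V_c]$. Then $X_a$ and $\eps_j^{-1}\Lie_{X_a}g$ are bounded by $C(\Lambda)e^{\rho/2}$, and
\[
\eps_j^{-1}\Lie_{X_a}g\to\sum c_{abc}\big(\Lie_{K_b'}(h_c^{\rm inv}+h_c^{\rm dec})-\Lie_{K_c'}(h_b^{\rm inv}+h_b^{\rm dec})\big).
\]
Since $K_b$ annihilates invariant tensors, $\limsup\eps_j^{-1}\|\Lie_{X_a}g\|_{t_j}\leq C\Lambda^{-\gamma_0}+C(\Lambda)\eta$. The limit of $X_a$ has rotational part within $C\eta$ of $K_a$, and Euclidean part at most $C(\Lambda)\eta^2$. After a linear recombination with bounded coefficients and a distant cutoff, the family is admissible at time $t_j$. We conclude that $e(t_j)\leq\eps_j/4$, a contradiction.

\textit{Step 3:} It follows that $e(t)=0$ for $t\ll0$, and a minimizing sequence subconverges to Killing fields. Killing fields persist under the flow, so the Killing algebra $\mathfrak g$ is independent of $t\ll0$. Since $\eta$ is arbitrary, every limit of $\mathfrak g$ in $\mathfrak k$ contains the ideal $\mathfrak{so}(m+1)$. Semisimple subalgebras are stable under perturbations of the bracket \cite{PR67}, and their representations are rigid. Hence, for $t\ll0$, $\mathfrak g$ has an ideal isomorphic to $\mathfrak{so}(m+1)$ which is close to the standard one in the chart at time $t$. Distinct simple ideals commute, so this ideal is unique, and therefore independent of $t$. It integrates to the desired action, by the stability of actions of compact groups.
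\end{proof}

If $l=k$ in Lemma \ref{split}, it follows that $M$ is the round cylinder. \textbf{Until the final two proofs, we assume that $M$ has positive sectional curvature.}

On the open dense set of principal orbits, the metric is locally a warped product $g_B+\varphi^2g_{S^m}$. Nonnegative curvature implies that $|\nabla\varphi|\leq1$ and that $\varphi$ is concave along horizontal geodesics. Let $W=\varphi^2/(2(m-1))$. For a suitably normalized basis $X_a$ of the Killing fields, we have $W=\sum|X_a|^2$ and $c\leq\sum|\nabla X_a|^2\leq C$. The Ricci flow equation gives
\begin{equation}\label{W}
\Box W=-1-|\nabla W|^2/W .
\end{equation}

\section{Caloric Coordinates and Asymptotics}

\begin{lemma}\label{E}
There is a $k$-dimensional space $E$ of invariant ancient solutions of $\Box z=0$, with $z(o,0)=0$, which has the following property. Let $|z|_t^2=\int|\nabla z|^2d\nu_t$. Then $\|\nabla z\|_t\leq C|z|_t$ for $t\ll0$. If $t_j\to-\infty$ and $|z_j|_{t_j}=1$, the rescaled functions $z_j$ subconverge to an affine function of unit slope on $\R^k$.
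\end{lemma}
\begin{proof}
For an invariant function $u$, let $b_t(u)\in\R^k$ be the average of $\nabla u$ in the chart at time $t$, with respect to $(4\pi)^{-k/2}e^{-|y|^2/4}dy$. Let $\mathcal C_t$ be the cone $\|\nabla u\|_t\leq2|b_t(u)|$. For heat solutions on $\R^k$, the vector $b_t$ is constant. If such a solution lies in $\mathcal C_{-1}$, then $|\nabla u-b|\leq C\Lambda^{-1/2}|b|e^{|y|/2}$ at time $-1/\Lambda$. Fix a large $\Lambda$. By a limiting argument, in which \eqref{moment} controls the region of large $\rho$, there is $t_0$ such that for $t\leq t_0$ the heat flow on $M$ maps $\mathcal C_{\Lambda t}$ into $\mathcal C_t$, with $|b_t|\geq\frac12|b_{\Lambda t}|$.

At time $\Lambda^it_0$, the cut-off linear functions, averaged over the group, form a $k$-dimensional subspace of the cone. We evolve this space, normalize it at time $t_0$, and let $i\to\infty$. The limit $E$ lies in all the cones $\mathcal C_{\Lambda^it_0}$. Each normalized blow-down is a nonconstant ancient heat solution on $\R^k$ with $|\nabla u|\leq C|t|^{1/4}e^{|y|}$ for $t\leq-1$. It is therefore affine.
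\end{proof}

Define $\alpha(t)=\sqrt{|t|}\sup\{\|\nabla^2z\|_t:z\in E,\,|z|_t=1\}$. By Lemma \ref{E}, \eqref{moment}, and interior estimates, $\alpha(t)\to0$ as $t\to-\infty$. Moreover, $\frac d{dt}|z|_t^2=-2\int|\nabla^2z|^2d\nu_t$. Hence $|z|_t\leq|z|_s\leq(s/t)^{0.01}|z|_t$ for $s\leq t\ll0$. Let $\mathcal H$ be the span of $\Ric$ and the tensors $\nabla^2z$, $z\in E$.

\begin{lemma}\label{growth}
For $h\in\mathcal H$ and $s\leq t\ll0$, we have $\|h\|_s\leq C(t/s)^{0.49}\|h\|_t$. In particular, $\alpha(s)\leq C(s/t)^{0.01}\alpha(t)$.
\end{lemma}
\begin{proof}
Suppose the estimate fails for $h_j$ and $t_j\to-\infty$. The quantity $|s|^{0.49}\|h_j\|_s$ tends to zero as $s\to-\infty$. Choose $s_j\leq t_j$ where it exceeds half its supremum over $s\leq t_j$. Rescale $s_j$ to $-1$, and normalize $\|h_j\|_{s_j}=1$. By \eqref{gain}, we obtain a nonzero invariant limit $h$ on the cylinder. It satisfies $\|h\|_s\leq2|s|^{-0.49}$ for $s<t_\infty:=\lim t_j/|s_j|$. Its Euclidean components, and $|s|$ times its spherical component, solve the heat equation on $\R^k$. Hence $h=(c+b\cdot z)\Ric$. If $t_\infty<0$, then $h$ vanishes at $t_\infty$. If $t_\infty=0$, the bound fails as $s\to0$. Both cases are impossible.
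\end{proof}

For tensor fields, we write $F=O(\eps)$ at time $t$ if, after rescaling $t$ to $-1$, we have $|\nabla^lF|\leq C_l\,\eps\,e^{C_l\rho}$ for all $l$. For instance, $\Rm$ and $W$ are $O(1)$, and $h=O(\|h\|_t)$ for $h\in\mathcal H$. We use three rules.
\begin{enumerate}
\item[$\bullet$] If $F=O(1)$, then an estimate $F=O(\alpha^j)$ need only be checked on $\{\rho\leq c\log\alpha^{-1}\}$.
\item[$\bullet$] A function with $\nabla F=O(\eps)$ differs from its $\nu_t$-average by $O(\eps)$.
\item[$\bullet$] Let $F$ be a scale-invariant function with $F=O(\eps_0)$ at time $s\leq2t$ and $\Box F=O(\eps(t'))$ on $[s,t]$, where $\eps$ varies by bounded factors on dyadic intervals. Then $F=O(\eps_0+\int_s^t\eps\,|t'|^{-1}dt')$ at time $t$. This follows from Duhamel's formula, \eqref{moment}, and interior estimates.
\end{enumerate}

Fix $t\ll0$, rescale it to $-1$, and let $z_i$ be a basis of $E$ which is orthonormal for $|\cdot|_t$. We write $\partial_iF=\langle\nabla z_i,\nabla F\rangle$ and $G_{ij}=\langle\nabla z_i,\nabla z_j\rangle=\delta_{ij}+O(\alpha)$. For $h\in\mathcal H$, define
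\[
P(h)=\sum h(X_a,X_a),\qquad c(h)=\int P\,d\nu_t,\qquad b_i(h)=\int\partial_iP\,d\nu_t .
\]
Then $P(\nabla^2z_j)=\frac12\partial_jW$ and $P(\Ric)=-\frac12\partial_tW$. Where $\rho\leq c\log\alpha^{-1}$, the vectors $\nabla z_i$ form an almost orthonormal horizontal frame. Therefore $\nabla W=O(\alpha)$, and $P(\Ric)=\frac12+O(\alpha)$ by \eqref{W}. We put $w=\int Wd\nu_t$ and $A_{ij}=-b_i(\nabla^2z_j)=-\frac12\int\partial_i\partial_jW\,d\nu_t$. The matrix $A$ is symmetric up to $O(\alpha^2)$.

\begin{lemma}\label{ode}
Let $h\in\mathcal H$ with $\|h\|_t=1$, and let $g_S=\varphi^2g_{S^m}$. Then $C^{-1}\leq|b|+|c|\leq C$, and
\[
h=\frac PWg_S+O(\alpha),\quad P=c+b\cdot z+O(\alpha),\quad\frac{dc}{dt}=O(\alpha),\quad\frac{db}{dt}=\frac4wAb+O(\alpha^2).
\]
The first identity is meant on $\{\rho\leq c\log\alpha^{-1}\}$.
\end{lemma}
\begin{proof}
Commuting derivatives of $z_i$ gives $\Rm(\nabla z_i,\cdot,\cdot,\cdot)=O(\alpha)$. Hence $F=h(\nabla z_i,\nabla z_j)$ satisfies $\Box F=O(\alpha)$. By Lemma \ref{growth}, the corresponding bounds for $F$ and $\Box F$ at an earlier time $s$ are smaller by a factor $(t/s)^{0.4}$. Integrating from $-\infty$, we obtain $F=O(\alpha)$. An invariant tensor has no mixed components, so the first identity follows.

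Let $u=\log\varphi$ and $p=P/W$, and let $h_B$ be the horizontal part of $h$. The spherical component of the Lichnerowicz equation is
\[
\Box p=p/W-2m|\nabla u|^2p-2\langle\nabla_B^2u,h_B\rangle .
\]
Combining this with \eqref{W} gives
\[
\Box P=-\frac2w\sum_j\partial_jW\,\partial_jP+O(\alpha^2).
\]
For any function $F$, we have $\Box\partial_iF=\partial_i\Box F-2\langle\nabla^2z_i,\nabla^2F\rangle$. Thus $\Box\partial_i\partial_jP=O(\alpha)$, and integration from $-\infty$ gives $\nabla^2P=O(\alpha)$. This proves the expansion of $P$. By \eqref{gain} and Lemma \ref{growth}, the norm $\|h\|_t$ is attained where $\rho\leq C$. Hence $|b|+|c|$ is bounded below. Finally, we integrate $\Box P$ and $\Box\partial_iP=-\frac2w\sum_jb_j\,\partial_i\partial_jW+O(\alpha^2)$ against $\nu_t$.
\end{proof}

\begin{lemma}\label{alpha}
We have $\alpha\leq C/|\tau|$.
\end{lemma}
\begin{proof}
We use the dichotomy of Merle and Zaag \cite{MZ98}. Choose orthonormal bases which move with velocity $O(\alpha^2)$ in $\tau$, and put $\beta_j=|t|^{-1/2}c(\nabla^2z_j)$. By Lemma \ref{ode}, $\alpha$ is comparable to $|A|+|\beta|$, and
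\begin{equation}\label{Abeta}
\frac{dA}{d\tau}=(4+o(1))A^2+O(\alpha^3),\qquad\frac{d\beta}{d\tau}=\frac\beta2+O(\alpha^2).
\end{equation}
For $\tau\ll0$, the condition $|\beta|\geq|A|$ is preserved forward in time. If it holds for all $\tau\ll0$, then $\alpha\leq Ce^{\tau/4}$. Otherwise, $|\beta|<|A|$ for all $\tau\ll0$. In that case $(\tr A)'\geq|A|^2$ and $|A'|\leq C|A|^2$. Since $A\to0$, we get $|A|\leq C\tr A$. The inequality $(\tr A)'\geq(\tr A)^2/k$ gives $\tr A\leq C/|\tau|$.
\end{proof}

Consequently, the inner products $|\cdot|_t^2$ converge as $t\to-\infty$, with error $O(|\tau|^{-1})$. From now on, $z=(z_1,\dots,z_k)$ is a fixed basis which is orthonormal for the limit, and $y=z/\sqrt{|t|}$. Lemma \ref{ode} and \eqref{Abeta} hold in this basis with $\alpha$ replaced by $|\tau|^{-1}$. The maximum principle gives $G\leq I$, and interior estimates give $|\nabla^2z|\leq C\sqrt R$. Integrating $\partial_tz=\Delta z$ shows that $y(o,t)\to0$.

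Since $\Ric>0$, there is, up to multiples, at most one linear relation among $\nabla^2z_1,\dots,\nabla^2z_k$ and $\Ric$. We distinguish two cases.
\begin{enumerate}
\item[$\bullet$] If there is no relation, we call $M$ an \emph{oval}. We put $k'=k$ and $f=-t$.
\item[$\bullet$] Otherwise, we call $M$ a \emph{soliton}. After rotating $z$ and rescaling the flow, we have $\nabla^2z_k=\Ric$. We put $k'=k-1$ and $f=z_k-t$.
\end{enumerate}
On a soliton, $|\nabla z_k|^2+R$ is constant, and the constant is $1$. The vector field $\partial_t+\nabla z_k$ preserves $g$, $f$, and $W$. For $i<k$, the function $(\partial_t+\nabla z_k)z_i$ is a bounded ancient heat solution. It is thus constant, and it tends to zero at $o$. So $z_i$ is preserved as well. We refer to this symmetry as \emph{steadiness}.

In both cases, we let $I'$ be the projection to the first $k'$ coordinates, and write $z'=I'z$ and $y'=I'y$.

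\begin{proposition}\label{asym}
We have $A=I'/(4|\tau|)+O(\tau^{-2}\log|\tau|)$ and
\[
W/|t|=1-(y^TAy-2\tr A)+O(\tau^{-2}),\qquad G=I+B(\tau)+O(\tau^{-2}),
\]
where $B=O(|\tau|^{-1})$ and $B'=O(\tau^{-2})$. Moreover, $\nabla^2z_i+\frac{z_i}{2|\tau|}\Ric=O(\tau^{-2}\log|\tau|)$ for $i\leq k'$.
\end{proposition}
\begin{proof}
By \eqref{W} and \eqref{Abeta}, we have $w=|t|(1+O(\tau^{-2}))$ and $\beta=O(\tau^{-2})$. For $e\in\R^{k'}$, let $h_e=\nabla^2(e\cdot z)-\mu(t)\Ric$, where $\mu(t)$ is chosen so that $c(h_e)=0$. Define a $k'\times k'$ matrix by $\hat Ae=-I'b(h_e)$. On a soliton, steadiness gives $b_k(h)=O(e^{\tau/2}\|h\|_t)$, and the last row and column of $A$ are $O(e^{\tau/2})$. In both cases, $|\hat Ae|$ is therefore comparable to $\|h_e\|_t$ after rescaling. Since $h_e\neq0$ for $e\neq0$, the matrix $\hat A$ is invertible.

We have $b(\Ric)=O(|\tau|^{-1})$, so $\hat A=A+O(\tau^{-2})$. Differentiating $c(h_e)=0$ gives $\mu'=O(|\tau|^{-1}|\hat Ae|)$. Lemma \ref{ode} now yields $|(\hat A'-4\hat A^2)e|\leq C\tau^{-2}|\hat Ae|$ for all $e$. Thus
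\[
|(\hat A^{-1})'+4I|\leq C\tau^{-2}|\hat A^{-1}| .
\]
Gronwall's inequality gives first $|\hat A^{-1}|\leq C|\tau|$, and then $\hat A^{-1}=4|\tau|I+O(\log|\tau|)$.

Next, apply Lemma \ref{ode} to $\nabla^2z_j$. This gives $\nabla G=O(\tau^{-2})$, $\partial_jW=-2(Az)_j+O(\tau^{-2})$, and the last assertion. We let $I+B$ be the average of $G$. The expansion of $W$ follows, because $\int z_iz_j\,d\nu_t=2|t|(\delta_{ij}+O(|\tau|^{-1}))$.
\end{proof}

We put $L=(\log|\tau|)^{3/4}$. Then $e^{CL}$ grows more slowly than any power of $|\tau|$, while $e^{-cL^2}$ decays faster than any power. On $\{\rho\leq3L\}$, the functions $y$ are coordinates on the orbit space, and $||y|-\rho|\leq C$.

\section{The Geometry Far from the Base Point}

By steadiness, it suffices to study points at which $f=|t|$. On an oval, this is no restriction.

\begin{lemma}\label{diam}
At points with $f=|t|\gg1$, we have $\rho\leq C|\tau|$, $W\leq Cf$, and $R\leq C\tau^2/f$. An oval is compact and has $R_\infty=0$. On a soliton, $f$ is proper and bounded below on each time slice, and $R_\infty=1$.
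\end{lemma}
\begin{proof}
Let $\gamma$ be a shortest geodesic from the orbit of $o$ to such a point $x$, with $\rho(x)\geq2$. Then $\gamma$ is horizontal, and $\varphi$ is concave and positive in its interior. On a soliton, assume for the moment that $\rho(x)\leq|t|^{1/4}$. Then $\int_\gamma\Ric(\gamma',\gamma')=o(1)$, by \eqref{ell} and \cite[Lemma 8.3]{Per02}. Since $y_k=o(1)$ at both ends, it follows that $(z_k\circ\gamma)'=o(1)$. In both cases, Proposition \ref{asym} gives $-C/|\tau|\leq(\varphi\circ\gamma)'\leq-c/|\tau|$ at $\rho=1$. The three bounds follow from concavity and \eqref{ell}.

On a soliton, we conclude that a regular level set of $f$ has a compact component. It bounds a compact domain in $M\cong\R^n$. So the strictly convex function $f$ has a minimum, and it is proper. At the minimum, $R=1$. The level sets are connected, so the additional assumption was harmless.
\end{proof}

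We define $a=-z'/(2\log f)\in\R^k$.

\begin{proposition}\label{models}
Suppose that $f(x_j,t_j)\to\infty$. Rescale so that $R(x_j,t_j)=1$, and subtract constants from $z$. After passing to a subsequence, $a(x_j,t_j)$ converges to a vector $a$, and the flows and the functions $z$ converge equivariantly to a limit on which
\begin{equation}\label{model}
\nabla^2z_i=a_i\Ric,\qquad G=I-R\,a\otimes a .
\end{equation}
The limit is $\R^k\times S^m$ if $a=0$. Otherwise, it is the product of $\R^{k-1}$ with the Bryant soliton. Moreover, for large $f$,
\begin{equation}\label{size}
cf\leq|z'|^2+W\leq Cf\log f,\qquad c\leq(W+|a|^2)R\leq C .
\end{equation}
\end{proposition}
\begin{proof}
\textit{Step 1:} We claim that, as $f\to\infty$,
\begin{equation}\label{hess}
|\nabla^2z_i-a_i\Ric|\leq o(1)\big(|a|+\sqrt f/\log f\big)R .
\end{equation}
This is trivial for $i>k'$. Consider a point $(x,t)$ with $f=|t|$. If $\rho\leq L$, all assertions follow from Proposition \ref{asym}. Suppose that $\rho>L$. By \eqref{moment} and Lemma \ref{diam}, there is $s\in[\tau^2t,t)$ with $\int\rho\,d\nu_{x,t;s}=L$. The mean of $z$ is $z(x,t)$. Applying \eqref{conc} to $\rho$ and to $z$, we obtain $|z'(x,t)|=(L+O(1))\sqrt{|s|}$. We also get $R(x,t)\geq\int R\,d\nu_{x,t;s}\geq c/|s|$.

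Let $L_1=(\log|\tau|)^{2/3}$. Let $\Omega$ be the set at time $s$ where $\rho\leq2L$ and $|z-z(x,t)|\leq L_1\sqrt{|s|}$. Its complement has measure at most $Ce^{-cL_1^2}$. We freeze $a=a(x,t)$ and consider the solution $h=\nabla^2z_i-a_i\Ric$. By Proposition \ref{asym}, we have on $\Omega$
\[
|h|\leq\frac{CL_1}{|\tau|\sqrt{|s|}}\leq\frac{CL_1}{L}\,\frac{|a|}{|s|}.
\]
Split the data at time $s$ into the parts supported inside and outside $\Omega$. By \eqref{sharp}, the first part contributes $o(1)|a|R$ at $(x,t)$. By \eqref{local} and H\"older's inequality, the second contributes at most $|\tau|^Ce^{CL-cL_1^2}|s|^{-1/2}$, which is negligible. This proves \eqref{hess}. Since $|\nabla^2z|\leq C\sqrt R$ and $R\leq C(\log f)^2/f$, we deduce $|a|^2R\leq C$.

Moreover, $W+t$ is a subsolution of the heat equation. Hence $t\leq\int(W+s)\,d\nu_{x,t;s}\leq-cL^2|s|/|\tau|$. It follows that
\begin{equation}\label{outside}
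cL^2f\leq|z'|^2\leq Cf\log f\qquad\text{if }f=|t|\text{ and }\rho>L .
\end{equation}

\textit{Step 2:} With $a$ still frozen, $F=I-G-R\,a\otimes a$ satisfies $\Box F_{ij}=2\langle\nabla^2z_i,\nabla^2z_j\rangle-2a_ia_j|\Ric|^2$. Its average at time $s$ is $o(1)$. At times in $[s,t]$, on the set $|z-z(x,t)|\leq L_1\sqrt{|s|}$, the estimate \eqref{hess} gives $|\Box F|\leq o(1)|a|^2R^2$. The complement again contributes at most $|\tau|^Ce^{-cL_1^2}$. The equation $\Box R=2|\Ric|^2$ implies $\int_s^t\!\int R^2\,d\nu\,dt'\leq CR(x,t)$. Thus $F(x,t)=o(1)$. The function $a$ becomes constant in the limit, and \eqref{model} follows.

\textit{Step 3:} By \eqref{model}, the limit splits off $\R^k$ if $a=0$. Otherwise, it is the product of $\R^{k-1}$ with a steady gradient soliton. If $W(x_j,t_j)\to\infty$ after rescaling, the fields $X_a/\varphi(x_j,t_j)$ give $m$ further parallel directions, and the limit is flat. So $W$ is bounded, and the action passes to a nontrivial action which preserves $z$. By stability, its principal orbits are spheres. Hence the nonflat factor is $S^m$ or a rotationally symmetric steady soliton. The latter is the Bryant soliton; see \cite{CC12}. On these models, $(W+|a|^2)R$ is bounded above and below. Together with \eqref{outside}, this gives \eqref{size}.
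\end{proof}

Let $\vartheta\in S^m$ be the angular coordinate, which is defined locally up to sign. We consider
\[
\xi=(z,\varphi\vartheta)\in\R^{n+1},\qquad\xi'=(z',\varphi\vartheta).
\]

\begin{corollary}\label{embedding}
The map $\xi$ is an equivariant diffeomorphism from an open subset of spacetime, containing $\{f\geq C\}$, onto a set $\{|\xi'|>C_0\}$. At the curvature scale, all derivatives of $\xi$ and of its inverse are uniformly bounded.
\end{corollary}
\begin{proof}
On the cylindrical model, $t=\mathrm{const}-W$. On the other model, $t=\mathrm{const}+a\cdot z-|a|^2f_{\rm Bry}$, where the potential $f_{\rm Bry}$ is a smooth function of $\varphi\vartheta$. So $\xi$ embeds the spacetime of each model. This gives the local statements. Now pass to the orbit space, and on a soliton restrict to one time slice. By \eqref{size}, $(z',W)$ is a proper local homeomorphism over the exterior of a half-ball in $\R^{k'}\times[0,\infty)$. This set is contractible, and the domain has one end. Hence the covering has one sheet, and the sign of $\vartheta$ can be chosen consistently.
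\end{proof}

\section{An Estimate for the Difference of Two Solutions}

Let $M$ and $\tilde M$ be two ovals, or two solitons, of type $(k,m)$. We allow $z'$ to be changed by a Euclidean motion and $t$ by a constant. This does not affect Proposition \ref{asym} or the results of Section 5. By Corollary \ref{embedding}, each solution is described on a fixed set $\{|\xi'|\geq C_1\}$ by a triple $(T,\Gamma,\bt)$. Here $T$ is the time function, $\Gamma$ is the inverse metric of its level sets, and $\bt$ is the time vector field. Let $f$, $R$, and $r=R^{-1/2}$ refer to the first solution. We fix $p=n+10$ and define
\[
D=\sum_{l=0}^{10}r^l\Big(r^{-2}|\partial_\xi^l(T-\tilde T)|+|\partial_\xi^l(\Gamma-\tilde\Gamma)|+r\,|\partial_\xi^l(\bt-\tilde\bt)|\Big),\qquad\omega=|\xi|^{1/2}\big(|\xi|^2R\big)^p .
\]
By \eqref{size}, $\log f/\log\tilde f\to1$ as $|\xi'|\to\infty$. So the two limits in Proposition \ref{models}, taken at the same points $\xi_j$, have the same $a$ and $W$. They differ only by a translation in time. Therefore
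\begin{equation}\label{rough}
D=R\,|T-\tilde T|+o(1)\leq(\log f)^C\qquad\text{as }|\xi'|\to\infty .
\end{equation}
In particular, $D/\omega\to0$ as $|\xi|\to\infty$.

\begin{proposition}\label{key}
There is a constant $C$ with the following property. If $t\ll0$ and $D/\omega$ has a positive maximum over $\{T\leq t\}$ at $\xi$, then $|\xi|^2R\leq C$ or $f\leq C$ at $\xi$.
\end{proposition}
\begin{proof}
Otherwise, there are maximum points $\xi_j$ with $|\xi_j|^2R\to\infty$ and $f\to\infty$. Let $\eps_j=D(\xi_j)$. We rescale so that $R(\xi_j)=1$ and translate so that $T(\xi_j)=0$. We pass to a model as in Proposition \ref{models}. The factor $|\xi|$ in the weight becomes constant, so
\begin{equation}\label{Dbound}
D\leq2\eps_jR^p
\end{equation}
on any given compact subset of $\{T\leq0\}$, for large $j$. On the model, $R^{-1}$ is comparable to $1+W$ for $t\leq0$, and $|\nabla W|$ is bounded.

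\textit{Step 1:} We have $\eps_j\to0$. If not, \eqref{rough} shows that $|T-\tilde T|/\eps_j\to1$ locally uniformly along a subsequence. This contradicts \eqref{Dbound} at points where $R$ is small.

\textit{Step 2:} Let $F_j(\xi)$ be the point reached from $\xi$ by following $\tilde\bt$ for the time $(T-\tilde T)(\xi)$. Then $F_j$ is equivariant, and $\tilde T\circ F_j=T$. By \eqref{Dbound}, the quantities
\[
\eps_j^{-1}(T-\tilde T),\quad\eps_j^{-1}(F_j^*\tilde g-g),\quad\eps_j^{-1}(F_j^*\tilde\bt-\bt),\quad\eps_j^{-1}(z\circ F_j-z)
\]
subconverge in $C^7_{\rm loc}$ to invariant limits $\theta$, $h$, $Y$, $\zeta$. These limits and their derivatives are bounded by $CR^{p-1}$. The field $Y$ is spatial. Since $z$ and $W$ are the same functions of $\xi$ for both solutions,
\begin{equation}\label{constraint}
\zeta=\theta\,\partial_tz,\qquad\sum h(X_a,X_a)=\theta\,\partial_tW .
\end{equation}
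Put $S=Y+\operatorname{div}h-\frac12\nabla\tr h$. Linearizing the Ricci flow and the heat equation, we obtain
\[
(\partial_t-\Delta_L)h=-\Lie_Sg,\qquad\Box\zeta=-\langle h,\nabla^2z\rangle-Sz .
\]

\textit{Step 3:} By \eqref{W}, we have $\Box(W+C)^{2-p}\geq(W+C)^{1-p}$ on the model if $C$ is large. Using this barrier and \eqref{vector}, we solve $\partial_tU-\Delta U-\Ric(U)=-S$ from $t=-\infty$. The solution is invariant, and $|U|+|\nabla U|\leq CR^{p-2}$. The tensor $h-\Lie_Ug$ solves the Lichnerowicz equation. The model is itself a cylindrical $\kappa$-solution, and \eqref{ell} gives $\|R^{p-2}\|_s\leq C|s|^{2-p}$ on it. Letting $s\to-\infty$ in \eqref{gain}, we conclude that $h=\Lie_Ug$. Then $\zeta-Uz$ solves the heat equation, and it vanishes for the same reason.

By \eqref{constraint}, the invariant spacetime field $U-\theta\,\partial_t$ annihilates $z$ and $W$. Since $m\geq2$, it has no component along the orbits. Since $\xi$ is an embedding, the field vanishes. Thus $\theta=0$ and $U=0$. It follows that $h$, $S$, and $Y$ vanish. The two triples therefore differ by $o(\eps_j)$ in $C^0_{\rm loc}$.

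\textit{Step 4:} We claim that they differ by $O(\eps_j)$ in $C^{11}$ near $\xi_j$ in $\{T\leq0\}$. Take an invariant compact neighborhood of the base point and a short interval $[-\delta,0]$. Identify the two flows by $F_j$ at time $-\delta$, and extend the identification along worldlines. By \eqref{Dbound}, the metrics and the functions $z$ then differ by $O(\eps_j)$ in $C^2$. Solve the harmonic map heat flow between the two metrics, with the identity as initial and boundary data. The solution is equivariant and $O(\eps_j)$-close to the identity in $C^1$.

In this gauge, one metric solves the Ricci--DeTurck flow with respect to the other. Interior estimates bound the difference of the metrics by $O(\eps_j)$ in every $C^l$ on a smaller neighborhood. The same holds for the DeTurck field, which is the difference of the time vector fields. The difference of the functions $z$ solves a linear parabolic equation with source $O(\eps_j)$, so it obeys the same bounds. Finally, $\tilde\varphi^2/\varphi^2$ is the ratio of the two metrics along the orbits. So $\varphi\vartheta$ also changes by $O(\eps_j)$ in every $C^l$. This proves the claim.

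Interpolating between Steps 3 and 4, we obtain $D(\xi_j)=o(\eps_j)$. This is a contradiction.
\end{proof}

\section{Spectral Analysis of the Difference}

On $\{|y|\leq L\}$, we regard $v=W/|t|-1$ and $H=G-I$ as functions of $(y,\tau)$. In this section, $\partial$ denotes the derivative in $y$. Since $\Box z=0$, a function of $(z,t)$ satisfies $\Box F=F_t-\sum G_{ij}F_{z_iz_j}$. Let $\mathcal A=\Delta_y-\frac12y\cdot\partial$. Equation \eqref{W} and the identity $\Box G_{ij}=-2\langle\nabla^2z_i,\nabla^2z_j\rangle$ become
\begin{equation}\label{system}
\begin{aligned}
v_\tau&=(\mathcal A+1)v+\langle H,\partial^2\rangle v-\frac{G(\partial v,\partial v)}{1+v},\\
H_\tau&=\mathcal AH+\langle H,\partial^2\rangle H-\frac m2\,\frac{G\partial v\otimes G\partial v}{(1+v)^2}+\mathcal Q(G,\partial H).
\end{aligned}
\end{equation}
The term $\mathcal Q$ comes from the horizontal part of $\nabla^2z$ and is quadratic in $\partial H$.

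\begin{proposition}\label{modes}
One of the following holds as $\tau\to-\infty$. The convergence is in $C^\infty_{\rm loc}$.
\begin{enumerate}
\item[(i)] $\tau^2(v-\tilde v,H-\tilde H)\to(y^TXy-2\tr X,\,mX)$ for a symmetric matrix $X=I'XI'\neq0$.
\item[(ii)] $|\tau|e^{-\tau/2}(v-\tilde v,H-\tilde H)\to(\beta\cdot y',0)$ for some $\beta\in\R^{k'}\setminus\{0\}$.
\item[(iii)] $e^{-\tau}(v-\tilde v,H-\tilde H)\to(\gamma,0)$ for some $\gamma\neq0$.
\item[(iv)] For large $f$, we have $D=0$ in the case of ovals, and $D\leq f^{-5/2}$ in the case of solitons.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1:} Let $\chi$ be a cutoff function of $y/L$. Put $u=\chi(v-\tilde v)$ and $J=\chi(H-\tilde H)$. Let $\iota=0$ for ovals and $\iota=1$ for solitons. We define
\[
Z=(u,J,\iota e^{3\tau}),\qquad N(\tau)=\sup_{\sigma\leq\tau}e^{(\sigma-\tau)/4}|Z(\sigma)|,
\]
where the first two components are measured in $L^2(e^{-|y|^2/4}dy)$. We claim that
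\begin{equation}\label{control}
\max_{\{T\leq t\}}D/\omega\leq C|t|^{-1/4}N(\tau).
\end{equation}
Consider a maximum point, at time $t_*\leq t$. If $f\leq C$ there, then we are on a soliton and $|\xi|\geq c|t|$. So $D/\omega\leq C|t|^{-2p}$. Otherwise, $|\xi|^2R\leq C$ by Proposition \ref{key}. Then $|y|\leq C$ by \eqref{size}, and $\rho\leq C$ by \eqref{outside} and steadiness. In this region, $T(z,\cdot)$ is the inverse function of $W(z,\cdot)$, whose derivative is close to $-1$. So the jets of $(T,\Gamma,\bt)$ and of $(v,H)$ determine each other smoothly. Interior estimates for \eqref{system} give $D\leq CN(\tau_*)$, while $\omega\geq c|t_*|^{1/4}$. This proves \eqref{control}.

In particular, on $\{|y|\leq L\}$ the differences $v-\tilde v$ and $H-\tilde H$, with two derivatives, are bounded by $L^CN$. We subtract the equations \eqref{system} and insert Proposition \ref{asym}. This gives
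\begin{equation}\label{lin}
\begin{aligned}
u_\tau&=(\mathcal A+1)u+\langle B,\partial^2\rangle u+|\tau|^{-1}\big(y'\cdot\partial u-\tfrac12\tr(I'J)\big)+\mathcal E_1,\\
J_\tau&=\mathcal AJ+\langle B,\partial^2\rangle J+\tfrac m4|\tau|^{-1}\big(y'\otimes\partial u+\partial u\otimes y'\big)+\mathcal E_2,
\end{aligned}
\end{equation}
with $|\mathcal E_1|+|\mathcal E_2|\leq|\tau|^{-1.9}N$. The cutoff errors are included, since they carry a factor $e^{-cL^2}$.

\textit{Step 2:} Write $Z=Z_++Z_-$, according to the nonnegative and negative spectrum of $(\mathcal A+1,\mathcal A,3)$. The negative spectrum lies in $(-\infty,-\frac12]$. The remaining terms in \eqref{lin} have norm at most $|\tau|^{-0.9}N$. Duhamel's formula gives $|Z_-|\leq C|\tau|^{-0.9}N$. Hence $N(\tau)\leq2\sup_{\sigma\leq\tau}e^{(\sigma-\tau)/4}|Z_+(\sigma)|$. If this supremum is positive and attained at $\sigma$, then $N(\sigma)\leq2|Z_+(\sigma)|$. Since $|Z_+|'\geq-|\sigma|^{-0.9}N$, the function $e^{\sigma/4}|Z_+|$ is increasing there. So $\sigma=\tau$, and we conclude that $N\leq2|Z_+|$.

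\textit{Step 3:} Write $Z_+=(\gamma+\beta\cdot y+y^TXy-2\tr X,\,K,\,\iota e^{3\tau})$, where $K$ is a constant matrix. We project \eqref{lin}, integrating by parts in the terms which involve $Z_-$. Up to errors bounded by $|\tau|^{-3/2}|Z_+|$, we obtain
\[
\frac{dX}{d\tau}=\frac{I'X+XI'}{|\tau|},\quad\frac{d}{d\tau}(K-mX)=0,\quad\frac{d\beta}{d\tau}=\frac\beta2+\frac{I'\beta}{|\tau|},\quad\frac{d\gamma}{d\tau}=\gamma+\psi_\tau(X,K).
\]
Here $\psi_\tau$ is linear, with $\psi_\tau=O(|\tau|^{-1})$ and $\partial_\tau\psi_\tau=O(\tau^{-2})$. After replacing $\gamma$ by $\gamma+\psi_\tau(X,K)$, this is a diagonal linear system with an integrable perturbation. The solutions of the diagonal system have the sizes
\[
1\gg|\tau|^{-1}\gg\tau^{-2}\gg e^{\tau/2}\gg|\tau|^{-1}e^{\tau/2}\gg e^\tau\gg e^{3\tau}.
\]
Levinson's theorem \cite[Theorem 1.3.1]{Eas89} shows that either $Z_+=0$, or $Z_+$ divided by one of these functions converges to a nonzero vector in the corresponding block.

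The first two sizes are excluded by Proposition \ref{asym} and the fact that $Z\to0$. The size $e^{\tau/2}$ belongs to $\beta_k$ on a soliton. There steadiness gives $\partial_{z_k}(W-\tilde W)=-\partial_t(W-\tilde W)$ in the coordinates $(z,t)$. So $\beta_k=o(N)$, and this size is excluded as well. The sizes $\tau^{-2}$, $|\tau|^{-1}e^{\tau/2}$, and $e^\tau$ give (i), (ii), and (iii), by interior estimates. In the remaining cases $N\leq C\iota e^{3\tau}$. Then (iv) follows from \eqref{control}, because $\omega\leq|t|^{1/4}|\tau|^C$ where $f=|t|$.
\end{proof}

\begin{proposition}\label{match}
If \eqref{hyp} holds, then alternative (iv) holds after a Euclidean motion of $\tilde z'$ and a translation of $\tilde M$ in time.
\end{proposition}
\begin{proof}
Let $S(y,\tau)$ be the matrix of $|t|\Ric$ in the orthonormal horizontal frame $G^{-1/2}\nabla z$. The horizontal Ricci tensor is $\Ric_B-m\varphi^{-1}\nabla_B^2\varphi$. So Proposition \ref{asym} gives
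\begin{equation}\label{S}
S=mA+O(\tau^{-2}).
\end{equation}
Let $S_0$ be the upper $k'\times k'$ block of $S(0,\tau)$. Since $y(o,t)\to0$, \eqref{hyp} and \eqref{S} imply that the eigenvalues of $S_0$ and $\tilde S_0$ agree up to $o(\tau^{-2})$. By Proposition \ref{modes}, $\tau^2(S_0-\tilde S_0)$ converges. The limit is $-mX$ in case (i) and zero otherwise.

Apply the last statement to two copies of $\tilde M$ whose coordinates $\tilde z'$ differ by a signed permutation. Averaging shows that $\tilde S_0$ is a scalar matrix up to $O(\tau^{-2})$. Choose $U_\tau\in O(k')$ with $S_0-U_\tau\tilde S_0U_\tau^{-1}=o(\tau^{-2})$, and a sequence along which $U_\tau\to U$. Then $S_0-U\tilde S_0U^{-1}=o(\tau^{-2})$ along this sequence. So (i) fails once $\tilde z'$ is rotated by $U$.

Adding $e\in\R^{k'}$ to $\tilde z'$ changes $\tilde v$ by $\frac12|\tau|^{-1}e^{\tau/2}(e\cdot y'+o(1))$. For a suitable $e$, both (i) and (ii) fail. Finally, a translation in time changes $\tilde v$ by $(\mathrm{const}+o(1))e^\tau$, with an arbitrary constant. This removes (iii).
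\end{proof}

\section{Uniqueness of Cylindrical $\kappa$-Solutions}

It remains to extend the comparison across the core of a soliton. This requires a lower bound for the curvature.

\begin{lemma}\label{ricci}
On a soliton, $\lambda_1+\lambda_2\geq c/(f\log f)$ for large $f$.
\end{lemma}
\begin{proof}
Let $f_0=f(x_0,0)$ be large, and put $\eps=1/\log f_0$. In this proof, $\rho$ and the symbol $O$ are based at $(x_0,0)$, with $\ell(p_t,t)\leq n/2$. The constants in \eqref{ell} and \eqref{moment} do not depend on $x_0$. We again write $\partial_i=\nabla z_i$.

Let $s=-\eps^{-2}f_0$. By steadiness, Lemma \ref{diam}, and \eqref{moment}, Proposition \ref{asym} applies around $p_s$. It gives
\begin{equation}\label{start}
G=I+O(\eps),\qquad\partial_i\partial_jW=-\tfrac\eps2I'_{ij}+O(\eps^{3/2})
\end{equation}
at time $s$. For $s\leq t\leq-f_0$, put $\hat\alpha=(\eps f_0/|t|)^{1/2}+\eps$. We have $|z-z(x_0,0)|\leq C(1+\rho)\sqrt{|t|}$. Hence \eqref{ell}, \eqref{size}, and \eqref{hess} give $\nabla^2z=O(\hat\alpha)$. They also show that $W$ is comparable to $|t|$ at $p_t$, and $G=I+o(1)$ there by \eqref{model}. As in Section 4, it follows that $\nabla W=O(\hat\alpha)$.

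Thus $\Box G$ and $\Box\partial_i\partial_jW$ are $O(\hat\alpha^2)$. Integrating from time $s$, we obtain $G=I+O(\eps)$ and $\nabla^2W=O(\eps)$. With these bounds, \eqref{W} and the commutator formula give $\Box\partial_i\partial_jW=O(\hat\alpha\eps)$. A second integration shows that \eqref{start} holds at time $-f_0$.

The horizontal part of $\nabla^2z$ is determined by $\nabla G$, so it is $O(\eps)$. We may therefore replace $\partial_i\partial_jW$ by $\nabla^2W(\nabla z_i,\nabla z_j)$ in \eqref{start}. On horizontal vectors, $\Ric\geq-m\varphi^{-1}\nabla^2\varphi\geq-\frac m2W^{-1}\nabla^2W$. Hence $\lambda_2\geq c\eps/f_0$ on $\{\rho\leq C\}$ at time $-f_0$. Finally, the reaction term in the evolution of $\Ric$ is nonnegative, so $\lambda_1+\lambda_2$ is a supersolution of the heat equation. Integrating against $\nu_{x_0,0;-f_0}$ completes the proof.
\end{proof}

The next argument follows the strategy used by Fang \cite{Fan26b} in dimension four. For the preservation of contraction conditions under the harmonic map heat flow, see Lee and Wan \cite{LW23}.

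\begin{proposition}\label{core}
Two solitons which satisfy alternative (iv) of Proposition \ref{modes} are isometric.
\end{proposition}
\begin{proof}
Matching the coordinates $\xi'$ at time $0$ gives a diffeomorphism $\Xi$ between the ends. The time slice is the graph $z_k=f(\xi')$, whose slope is at most $C\sqrt f$. So (iv) implies
\[
|\Xi^*\tilde g-g|+|\tilde f\circ\Xi-f|\leq CfD\leq Cf^{-3/2}.
\]
We may assume that $\min\tilde f\leq\min f$. Extend $\Xi$ to a smooth map $M\to\tilde M$. It is proper, of degree $\pm1$. We say that a map is two-contracting if its singular values $\sigma_1\geq\dots\geq\sigma_n$ satisfy $\sigma_1^2+\sigma_2^2\leq2$.

\textit{Step 1:} Let $\Phi_\delta$ be the flow of $-\nabla\tilde f$, so that $\Phi_\delta^*\tilde g$ decreases in $\delta$. By Lemma \ref{ricci}, $\Phi_\delta\circ\Xi$ is two-contracting outside a fixed compact set for all $\delta\geq1$. Since $\widetilde\Ric>0$, it is two-contracting everywhere for some large $\delta_0$.

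Choose a nonincreasing function $\delta(s)$ which equals $\delta_0$ for $s\leq s_0$, tends to zero, and satisfies $|\delta'|\leq c_1\delta/(s\log s)$. This is possible because $\int^\infty ds/(s\log s)=\infty$. Let $\Theta(x)=\Phi_{\delta(\tilde f(x))}(x)$. On $\{\tilde f\geq s_0\}$, we have
\[
\big|\Theta^*\tilde g-\tilde g+2\delta\,\widetilde\Ric+2\delta'\,d\tilde f\otimes d\tilde f\big|\leq C(\delta_0)\tilde f^{-3/2}.
\]
If $c_1$ is small and $s_0$ is large, Lemma \ref{ricci} shows that $F_0=\Theta\circ\Xi$ is two-contracting. Moreover, $\tilde f\circ F_0-f\to0$ at infinity.

\textit{Step 2:} Evolve $F_0$ by the harmonic map heat flow from $(M,g(t))$ to $(\tilde M,\tilde g(t))$, $t\geq0$. We choose frames which diagonalize $dF$ at a point, and denote the sectional curvatures of the target by $\tilde K_{ij}$. With $D_t$ the covariant time derivative, the Bochner formula gives
\[
\big((D_t-\Delta)(g-F^*\tilde g)\big)_{ii}\geq2\sigma_i^2\sum_{j\neq i}\tilde K_{ij}(1-\sigma_j^2).
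\]
Let $\mu=2-\sigma_1^2-\sigma_2^2$. We have $1-\sigma_j^2\geq\mu/2$ for $j\geq3$, and $\sigma_1^2+\sigma_2^2-2\sigma_1^2\sigma_2^2\geq(\sigma_1^2+\sigma_2^2)\mu/2$. Hence $\Box\mu\geq-C|\mu|$ in the barrier sense, and $F_t$ remains two-contracting. In particular, $dF$ stays bounded. The flow therefore exists for all $t\geq0$, with uniform derivative bounds for $t\geq1$. Each $F_t$ is at bounded distance from $F_0$, so it is surjective.

\textit{Step 3:} The function $u=\tilde f\circ F-f=\tilde z_k\circ F-z_k$ satisfies
\begin{equation}\label{super}
\Box u=\sum_i(1-\sigma_i^2)\widetilde\Ric_{ii}=\sum_{i<j}\tilde K_{ij}(2-\sigma_i^2-\sigma_j^2)\geq0 .
\end{equation}
With respect to $\nu_{x,t;0}$, the function $f(\cdot,0)=z_k$ has mean at least $t+\min f$ and variance at most $2t$. Since $u(\cdot,0)$ tends to zero at infinity, we get $\inf_Mu(\cdot,t)\geq-o(1)$ as $t\to\infty$.

Let $t_j\to\infty$, and let $x_j$ be a point which $F_{t_j}$ maps to the minimum of $\tilde f$. Then $u(x_j,t_j)=\min\tilde f-f(x_j,t_j)\leq0$, so $f(x_j,t_j)$ is bounded. By steadiness, we obtain a limit flow between the same two solitons. On it, $u\geq0$, and $u$ vanishes at one point. By the strong maximum principle, the right hand side of \eqref{super} vanishes at earlier times. Since $\tilde K_{ij}>0$ and $n\geq3$, all $\sigma_i$ equal $1$. The limit map is a local isometry between complete simply connected manifolds, and hence an isometry.
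\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Split off the Euclidean factors by Lemma \ref{split}. By \eqref{S} and Proposition \ref{asym}, exactly $k'$ of the numbers $|t||\tau|\lambda_i(o,t)$, $i\leq k$, tend to $m/4$, and the others tend to zero. Here $k'=0$ for the round cylinder. By Lemma \ref{diam}, the nonflat factor is a soliton exactly when $R_\infty>0$. So the two nonflat factors are both round spheres, both ovals, or both solitons, and they have the same type. In the last case, a common rescaling makes $R_\infty=\tilde R_\infty=1$, which is the normalization of Section 4.

The case of spheres is trivial. For ovals, Proposition \ref{match} gives $D=0$ for large $f$. So the flows are isometric for $t\ll0$, and therefore for as long as both are defined. For solitons, we apply Propositions \ref{match} and \ref{core}.
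\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
Suppose that $\Q=\tilde\Q$. By Theorem \ref{BL}, there are points $o_t\in\tilde M$ with $\tilde\rho\leq C$ at which the rescaled Ricci eigenvalues and the rescaled $|\nabla R|$ agree with those at $(o,t)$ up to $O(|\tau|^{-3})$. On both solutions, Proposition \ref{asym} gives $|t|^{3/2}|\nabla R|=\frac m{4|\tau|}(|y'|+o(1))$. Hence $\tilde y'(o_t)\to0$. The rescaled eigenvalues are independent of the remaining coordinates up to $O(e^{\tau/2})$, by the splitting and by steadiness. So \eqref{S} allows us to replace $o_t$ by $\tilde o$, and \eqref{hyp} holds. The first assertion now follows from Theorem \ref{main}.

The solution $\mathcal M_\Q$ has $R_\infty=0$ by Lemma \ref{diam}. This proves the assertions on $R_\infty=0$ and on compact solutions. If $R_\infty>0$, then the nonflat factor is a soliton, and $k'<k$. By \eqref{hyp}, $\mathcal M_\Q$ has the same $k'$. So it is noncompact, and $q_1=0$.
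\end{proof}

\end{document}
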